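# Large-data $L^2$ well-posedness for nonlocal NLS with critical symbol growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $i\partial_tu+\partial_x^2u=(a(D)|u|^2)u$ is locally well-posed for all data in $L^2(\mathbb R)$ when $a$ is a symbol of the critical order one plus an arbitrary $o(|\xi|)$ term. For real symbols $a=\sigma(\xi+|\xi|)+o(|\xi|)$ we prove global well-posedness whenever $\sigma\|u(0)\|_2^2>-2\pi$. This covers the intermediate NLS and the Calogero–Moser derivative NLS, with no smallness or Hardy-space assumption. For the latter equation we also prove scattering and an exact space-time identity.

## 1. Introduction

We study
$$i\partial_tu+\partial_x^2u=(a(D)|u|^2)\,u,\qquad u(0)=\phi\in L^2(\mathbb R),\qquad D=-i\partial_x. \tag{1.1}$$
Symbols of order one are $L^2$-critical. The main examples, with $\sigma,\gamma\in\mathbb R$ and $h>0$, are:

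- the Calogero–Moser derivative NLS (CM), with $a=\sigma(\xi+|\xi|)$;
- the intermediate NLS (INLS), with $a=\sigma\xi(1+\coth h\xi)+\gamma$.

They are defocusing for $\sigma>0$ and focusing for $\sigma<0$.

We use Hadama's notion of solution [H1]. A *solution* on $I$ is a function $u\in C(I;L^2)$ with $|u|^2\in L^2_{\rm loc}(I;H^{1/2})$ and $u(t)=S_V(t)\phi$. Here $V=a(D)|u|^2$, and $S_V$ is the linear propagator with potential $V$ (see §2). The *solution map* on $I$ is
$$\phi\mapsto(u,|u|^2)\in L^\infty(I;L^2)\times L^2(I;\dot H^{1/2}).$$
The change $u\mapsto\bar u(-t,-x)$ replaces $a$ by $\bar a$, so we mostly consider $t\ge0$.

### Previous results

- Hadama [H1] proved local well-posedness in $L^2$ if $|a(\xi)|\lesssim\langle\xi\rangle^{1-\delta}$ with $\delta>0$, and global well-posedness if $a$ is also real.
- Hadama [H2] reached critical symbols, including CM and INLS, for **small** $L^2$ data. That paper also proves small-data scattering for CM.
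- For **large** data, Chapouto, Forlano and Laurens [CFL2] proved local well-posedness of CM and INLS in $H^s$ for $s>0$, improving [dMP, CFL1]. Their global result for $0<s<\frac12$ requires $\gamma=0$ and mass below a threshold $M^*>0$, under which the flow preserves $L^2$-equicontinuity on bounded time intervals. They conjecture that $M^*=\infty$ for $\sigma=1$. For CM with $\sigma=-1$ they note that $M^*\le2\pi$ and leave equality open.
- For CM in the **Hardy space** $L^2_+$, Killip, Laurens and Vişan [KLV], following Gérard and Lenzmann [GL], proved global well-posedness when $\sigma\|\phi\|_2^2>-2\pi$. Chen [C] proved scattering in $L^2_+$ for $\sigma>0$. See [KLMV, TZ] for further long-time results in $L^2_+$.
- For focusing CM, Kim and Kwon [KK] proved scattering for data in $H^1\cap\langle x\rangle^{-1}L^2$ under a mass restriction.

### New results

Our hypothesis on the complex-valued symbol is the following.

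**(H)** $a=a_1+a_0$, where $a_1\in C^3(\mathbb R\setminus\{0\})$ satisfies $|a_1^{(k)}(\xi)|\le\Lambda|\xi|^{1-k}$ for $0\le k\le3$, and $a_0$ is measurable, locally bounded, and $o(|\xi|)$ as $|\xi|\to\infty$.

**Theorem A.** Assume (H). For every $\phi\in L^2(\mathbb R)$, (1.1) has a unique maximal solution on an interval $[0,T^*)$ with $T^*>0$. If $T^*<\infty$, then $\||u|^2\|_{L^2([0,T^*);H^{1/2})}=\infty$. For each $T<T^*$, the solution map on $[0,T]$ is defined, Lipschitz and real-analytic near $\phi$.

In the next three statements, $\sigma\in\mathbb R$ and $M>0$ satisfy $\sigma M>-2\pi$, and $\mathcal B_M=\{\phi\in L^2(\mathbb R):\|\phi\|_2^2\le M\}$.

**Theorem B.** Let $a=\sigma(\xi+|\xi|)$ and $\phi\in\mathcal B_M$. The solution exists on $\mathbb R$ and satisfies $\||u|^2\|_{L^2(\mathbb R;\dot H^{1/2})}\le C(\sigma,M)$. The limits $\lim_{t\to\pm\infty}e^{-it\partial_x^2}u(t)$ exist in $L^2$, and the solution map on $\mathbb R$ is Lipschitz on $\mathcal B_M$. Moreover,
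$$\int_{\mathbb R}\big\||D|^{1/2}|u|^2\big\|_{2}^2\,dt+\frac\sigma3\iint_{\mathbb R^2}|u|^6\,dx\,dt=\frac12\|\phi\|_2^4. \tag{1.2}$$

**Theorem C.** Let $a=\sigma(\xi+|\xi|)+a_0$ with $a_0$ as in (H). There is $T=T(a,M)>0$ such that the solution map on $[0,T]$ is defined and Lipschitz on $\mathcal B_M$. If $\operatorname{Im}a_0\le0$, solutions with data in $\mathcal B_M$ exist for all $t\ge0$, and
$$\|u(t)-u'(t)\|_2\le Ce^{Ct}\|\phi-\phi'\|_2,\qquad C=C(a,M). \tag{1.3}$$
If $a_0$ is real, they exist on $\mathbb R$ and conserve mass.

**Corollary D.** For all $h>0$ and $\gamma\in\mathbb R$, INLS is globally well-posed on $\mathcal B_M$. The INLS and CM flows preserve equicontinuity of subsets of $\mathcal B_M$ on bounded time intervals. Hence $M^*=\infty$ for $\sigma=1$, as conjectured in [CFL2], and $M^*=2\pi$ for CM with $\sigma=-1$.

The case $\sigma=0$ of Theorem C already contains the main theorem of [H1]. For $\sigma=0$, (1.2) is the Ozawa–Tsutsumi identity [OT]. To my knowledge, the nonlinear identity is new.

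The constant $2\pi$ is sharp for CM. For $\sigma=-1$, the static solution $\mathcal R=\sqrt2/(x+i)$ of [GL] has mass $2\pi$. Its pseudoconformal transform $(1-t)^{-1/2}e^{-ix^2/(4(1-t))}\mathcal R(x/(1-t))$ concentrates at a point as $t\uparrow1$.

For merely measurable symbols of exactly linear growth, we do not remove the smallness assumption of [H2].

### Method and credits

Section 2 gives a short proof of critical bilinear estimates. Estimates of this strength for $S_V$ were first proved, differently, in [H2]. Our proof also yields a causality property.

For large data, the linearized nonlinearity need not be small, even on short intervals. In §3 we cut a free wave into slices of small mass and use causality to show that this operator is essentially triangular. Sections 2–4 do not use integrability.

Section 5 uses the Lax pair of [GL, KLV], in its full-line form from [CFL1]. It also uses the relation (5.1), which underlies the explicit formulas of [G, KLV], together with positive commutator arguments in the spirit of Mourre. The passage from Theorem B to Theorem C follows the strategy of Tao, Vişan and Zhang [TVZ].

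**Notation.** The Fourier transform is unitary, $\langle f,g\rangle=\int f\bar g$, and $\Pi_\pm=\mathbf 1_{\pm D>0}$. We write $S(t)=e^{it\partial_x^2}$, and $Sf$ denotes the free wave $t\mapsto S(t)f$. We identify $\dot H^{\pm1/2}$ with $L^2(|\xi|^{\pm1}d\xi)$ through the Fourier transform.

## 2. Linear estimates

Let $I=[0,T]$; other compact intervals are treated by translation. The implicit constants in the estimates of this section do not depend on $I$. Put
$$Y=L^2(I;\dot H^{1/2}),\qquad Y'=L^2(I;\dot H^{-1/2}),\qquad \mathcal V=Y'+L^1(I;L^\infty),$$
$$\mathcal DF(t)=-i\int_0^tS(t-s)F(s)\,ds,\qquad \mathcal D'F(t)=i\int_t^TS(t-s)F(s)\,ds.$$
Let $X$ be the Banach space of $u\in C(I;L^2)$ with
$$\|u\|_X=\|u\|_{L^\infty L^2}+\sup_{\|g\|_2=1}\|u\,\overline{Sg}\|_Y<\infty.$$

For $\beta\in L^2(\mathbb R^2)$, define the unitary transform
$$\tilde\beta(k,r)=\frac1{\sqrt{2\pi}}\int e^{-ikx}\beta(x+\tfrac r2,x-\tfrac r2)\,dx.$$
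It turns $\mathbf S(t)=e^{it(\partial_x^2-\partial_y^2)}$ into transport: $\widetilde{\mathbf S(t)\beta}(k,r)=\tilde\beta(k,r-2kt)$.

If $\beta=f\otimes\bar g$, then $\tilde\beta$ is continuous, bounded by $\|f\|_2\|g\|_2$, and $\tilde\beta(k,0)=\widehat{f\bar g}(k)$. Hence
$$\big(Sf\,\overline{Sg}\big)^{\wedge}(t,k)=\tilde\beta(k,-2kt),\qquad \|Sf\,\overline{Sg}\|^2_{L^2(\mathbb R;\dot H^{1/2})}=\tfrac12\|f\|_2^2\|g\|_2^2. \tag{2.1}$$
The second formula is that of [OT]. It gives $\|Sf\|_X\le2\|f\|_2$.

For $G\in L^1(I;L^2(\mathbb R^2))$, set
$$\mathcal T_\pm G=\int_I\mathbf S(-s)\big[\mathbf 1_{\pm(y-x)>0}\,G(s)\big]\,ds.$$

**Lemma 2.1.** Let $F_1,F_2\in L^1L^2$ and $v=Sg+\mathcal DF_2$. Write $G=F_1\otimes\bar v-u\otimes\bar F_2$.

1. If $u=Sf+\mathcal DF_1$, then $\|\Pi_\pm(u\bar v)\|_Y\le\|f\|_2\|g\|_2+\|\mathcal T_\pm G\|_2$.
2. If $u=\mathcal D'F_1$, then $\|\Pi_\mp(u\bar v)\|_Y\le\|\mathcal T_\pm G\|_2$.

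*Proof.* In case 1, Duhamel's formula for $u\otimes\bar v$ gives
$$\widehat{u\bar v}(t,k)=\widetilde{f\otimes\bar g}(k,-2kt)-i\int_0^t\tilde G(s,k,2k(s-t))\,ds.$$
For $\pm k>0$, the condition $s<t$ is equivalent to $\pm r<0$, where $r=2k(s-t)$. Since $r$ is the variable $x-y$, the right side equals $\tilde\beta_\pm(k,-2kt)$ with $\beta_\pm=f\otimes\bar g-i\mathcal T_\pm G$. Integrate its squared modulus against $|k|\,dk\,dt$.

In case 2 we have $\widehat{u\bar v}(t,k)=i\int_t^T\tilde G(s,k,2k(s-t))\,ds$. For $\mp k>0$, the condition $s>t$ is again $\pm r<0$, and we conclude in the same way. ∎

**Lemma 2.2.** For $V\in Y'\cap L^1L^\infty$ and $v,w\in X$,
$$\|\mathcal T_\pm(Vw\otimes\bar v)\|_2\lesssim\|V\|_{Y'}\|w\|_X\|v\|_X.$$

*Proof.* We treat the sign $+$; the other is symmetric. By the singular value decomposition, it suffices to test against finite sums $\sum\alpha_je_j\otimes\bar f_j$, where $(e_j)$ and $(f_j)$ are orthonormal, $\alpha_j\ge0$ and $\sum\alpha_j^2=1$. Put
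$$p_j=w\,\overline{Se_j},\qquad q_j=\bar v\,Sf_j,\qquad P_j=\int_x^\infty p_j,\qquad Q_j=\int_x^\infty q_j.$$
The pairing equals $\iint Vh\,dx\,dt$, where $h=\sum\alpha_jp_jQ_j$. At each time, Bessel's inequality gives
$$\sum_j|P_j(x)|^2\le\|w\|_2^2,\qquad\sum_j|Q_j(x)|^2\le\|v\|_2^2.$$
For smooth Littlewood–Paley projections, with $N\in2^{\mathbb Z}$, it follows that
$$\|Q_{j,\le N}\|_{L^\infty_x\ell^2_j}\lesssim\|v\|_2,\qquad\|p_{j,\le N}\|_{L^\infty_x\ell^2_j}\lesssim N\|w\|_2.$$
Also $\|Q_{j,N}\|_2\lesssim N^{-1}\|q_{j,N}\|_2$.

For almost every $t$ we have $p_j\in L^1\cap\dot H^{1/2}\subset L^2$, and $Q_j$ is bounded and uniformly continuous. So $h$ is the $L^2$ sum of the telescoping series with terms
$$h_N=\sum_j\alpha_j\big(p_{j,N}Q_{j,\le N}+p_{j,\le N/2}Q_{j,N}\big).$$
Each $h_N$ has frequencies $|\xi|\lesssim N$. Cauchy–Schwarz, first in $N$ and then in $j$, gives
$$\|h\|_{\dot H^{1/2}}^2\lesssim\sum_NN\|h_N\|_2^2\lesssim\sum_j\alpha_j^2\Big(\|v\|_2^2\|p_j\|^2_{\dot H^{1/2}}+\|w\|_2^2\|q_j\|^2_{\dot H^{1/2}}\Big).$$
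Integrating in time yields $\|h\|_Y\lesssim\|v\|_X\|w\|_X$. ∎

The same bound with $\|V\|_{L^1L^\infty}$ in place of $\|V\|_{Y'}$ is trivial. Exchanging $x$ and $y$ and conjugating gives both bounds for $\mathcal T_\pm(v\otimes\overline{Vw})$.

By duality, $\|\mathcal D(Vw)\|_{L^\infty L^2}\le\|V\|_{Y'}\|w\|_X$. Combine this with Lemmas 2.1 and 2.2 for $v=Sg$, and use the density of $Y'\cap L^1L^\infty$ in $Y'$. This defines $\mathcal D(Vw)$ for all $V\in\mathcal V$, with
$$\|\mathcal D(Vw)\|_X\lesssim\|V\|_{\mathcal V}\|w\|_X. \tag{2.2}$$

Let $Z$ be the space of sums $u=Sf+\sum_k\mathcal D(V_kw_k)$, with norm
$$\|u\|_Z=\inf\Big(\|f\|_2+\sum_k\|V_k\|_{\mathcal V}\|w_k\|_X\Big).$$
By (2.2), $Z$ is a Banach space embedded in $X$, and restriction $Z(I)\to Z(I')$ to subintervals is uniformly bounded. Since $\mathcal D'(Vw)-\mathcal D(Vw)$ is a free wave, we also have $\|\mathcal D'(Vw)\|_Z\lesssim\|V\|_{\mathcal V}\|w\|_X$.

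**Proposition 2.3.**

(a) $\|u\bar v\|_Y\lesssim\|u\|_Z\|v\|_Z$.

(b) (Causality.) Let $V\in Y'$, $w\in X$ and $v\in Z$. Suppose that $w(t,x)v(t,y)=0$ whenever $\pm(y-x)>0$. Then
$$\|\Pi_\pm(\bar v\,\mathcal D(Vw))\|_Y+\|\Pi_\mp(\bar v\,\mathcal D'(Vw))\|_Y\lesssim\|V\|_{Y'}\|w\|_X\|v-Sv(0)\|_Z.$$

*Proof.* For finite sums with potentials in $L^1L^\infty$, (a) follows from Lemmas 2.1 and 2.2. The general case follows by approximation.

In (b) we may assume $V\in Y'\cap L^1L^\infty$. Truncate and regularize a nearly optimal representation of $v$ to get such finite sums $v_n\to v$, and apply Lemma 2.1. The first source term contributes $\mathcal T_\pm(Vw\otimes\bar v_n)$, which tends to $\mathcal T_\pm(Vw\otimes\bar v)=0$. Lemma 2.2 bounds the second source term as claimed. ∎

**The propagator.** Let $V\in\mathcal V$. Split $I$ into intervals on which $\|V\|_{\mathcal V}$ is small. By (2.2), the equation $u=S\phi+\mathcal D(Vu)$ has a unique solution $u=:S_V\phi$ in $X$. This solution belongs to $Z$ and depends continuously on $V$.

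Since $L^2(I;H^{-1/2})\subset\mathcal V$, this is the continuous extension of the classical propagator to such potentials. It therefore agrees with the propagators of [H1, H2]. For $V\in L^2H^{-1/2}$, smooth approximation and Proposition 2.3(a) give
$$\|u(t)\|_2^2=\|\phi\|_2^2+2\operatorname{Im}\int_0^t\langle V,|u|^2\rangle\,ds.$$
For solutions of (1.1), mass is thus conserved if $a$ is real, and nonincreasing if $\operatorname{Im}a\le0$.

## 3. The linearized operator

In this section constants may depend on $M$ and $\Lambda$, but not on $I$. For a free wave $z$, put
$$[z]_I=\||z|^2\|_Y+\|z\|^2_{L^4(I;L^\infty)}.$$
By (2.1) and the Strichartz inequality, $[z]_{\mathbb R}\lesssim\|z(0)\|_2^2$. Define a real-linear operator on $Z$ by
$$\mathcal K_zw=\mathcal D\big(z\,a_1(D)(\bar zw+z\bar w)\big).$$

**Proposition 3.1.** There is $\eta_0=\eta_0(M,\Lambda)>0$ with the following property. If $\|z(0)\|_2^2\le M$ and $[z]_I\le\eta_0$, then $1-\mathcal K_z$ is invertible on $Z$, and $\|(1-\mathcal K_z)^{-1}\|\le C(M,\Lambda)$.

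Call $m$ *admissible* if $|m^{(k)}(\xi)|\lesssim|\xi|^{-k}$ for $\xi\ne0$ and $0\le k\le3$. By dyadic decomposition, the kernels of $m(D)$ and $|D|m(D)$ are then $O(|x|^{-1})$ and $O(|x|^{-2})$ away from the origin.

**Lemma 3.2.** For admissible $m$ and finite families $\phi_i,\psi_i\in L^2$,
$$\Big|\sum_i\big\langle m(D)(S\phi_i\,\overline{Sg}),\,Sf\,\overline{S\psi_i}\big\rangle_Y\Big|\lesssim\Big\|\sum_i\phi_i\otimes\psi_i\Big\|_{L^2(\mathbb R^2)}\|f\|_2\|g\|_2.$$

*Proof.* Since $I$ is a difference of two half-lines and $S(T)$ is unitary, we may replace $I$ by $[0,\infty)$. We may assume that $m$ is supported in $k>0$, the other half-line being symmetric. By smooth truncation and dominated convergence, we may also assume that the kernel $\kappa$ of $m(D)$ is integrable.

Use (2.1), the substitution $r=-2kt$, and Plancherel. With $\Psi=\sum\phi_i\otimes\psi_i$ and $\Xi=f\otimes g$, the sum becomes
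$$\frac12\iiint_{r<0}\kappa(x-x')\,\Psi(x'+\tfrac r2,x-\tfrac r2)\,\overline{\Xi(x+\tfrac r2,x'-\tfrac r2)}\,dx\,dx'\,dr.$$
Set $y=(x+x')/2$, $q=r+x-x'$ and $q'=r-x+x'$. The expression is then
$$\frac14\iiint\mathbf 1_{q+q'<0}\,\kappa\big(\tfrac{q-q'}2\big)\,\Psi(y+\tfrac{q'}2,y-\tfrac{q'}2)\,\overline{\Xi(y+\tfrac q2,y-\tfrac q2)}\,dq\,dq'\,dy.$$
The kernel in $(q,q')$ defines a bounded operator on $L^2(\mathbb R)$:

- for $q,q'<0$ it is a convolution kernel with bounded symbol;
- for $q,q'>0$ it vanishes;
- for $qq'<0$ it is $O((|q|+|q'|)^{-1})$, so Hilbert's inequality applies.

Cauchy–Schwarz in $y$ finishes the proof. ∎

*Proof of Proposition 3.1.* Let $b=a_1(D)|D|^{-1}$, and let $\mathcal C$ be complex conjugation. On the Hilbert space $Y$, define the bounded operators
$$\mathcal Ly=\bar z\,\mathcal D(z|D|y),\qquad K=(1+\mathcal C)\mathcal Lb.$$
We have $\mathcal K_z=K_1K_2$ and $K=K_2K_1$, where $K_1y=\mathcal D(z\,a_1(D)y)$ and $K_2w=\bar zw+z\bar w$. Both factors are bounded, by Proposition 2.3(a) and the definition of $Z$. Since $(1-K_1K_2)^{-1}=1+K_1(1-K)^{-1}K_2$, it suffices to show that $\|K^p\|\le\frac12$ for some $p=p(M,\Lambda)$.

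By continuity we may assume that $z(0)$ is Schwartz. Let $\eta=[z]_I$, and fix integers $p,n\ge1$. Below, $o(1)$ denotes a quantity whose norm tends to zero as $\eta\to0$ for fixed $p,n$, uniformly in $z$ and $I$. We always take $\eta$ small in terms of $n$. Constants without subscripts do not depend on $p$ or $n$.

**Step 1: slicing.** Let $\rho=|z|^2$ and $\mu(t,x)=\int_{-\infty}^x\rho$. Choose $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$ and $\sum_j\chi(\cdot-j)=1$. Put
$$\chi_j(s)=\chi(ns/M-j),\qquad z_j=\chi_j(\mu)z,\qquad\phi_j=z_j(0),\qquad0\le j\le n.$$
Then $z=\sum z_j$ and $\|z_j(t)\|_2^2\le2M/n$.

Using $\mu_t=-2\operatorname{Im}(\bar zz_x)$ and $2\rho z_x=(\rho_x+2i\operatorname{Im}\bar zz_x)z$, we find
$$(i\partial_t+\partial_x^2)z_j=V_jz,\qquad V_j=2\partial_x\big(\chi_j'(\mu)\rho\big)-\chi_j''(\mu)\rho^2.$$
For any bounded Lipschitz $h$ we have $\int|h(x)-h(y)|^2|x-y|^{-2}dy\lesssim\|h\|_\infty\|h'\|_\infty$. Take $h=\chi_j'(\mu)$. The difference-quotient formula for the $\dot H^{1/2}$ norm gives
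$$\|h\rho\|^2_{\dot H^{1/2}}\le C_n\big(\|\rho\|_{\dot H^{1/2}}^2+\|\rho\|_2^2\|\rho\|_\infty\big)\le C_n\big(\|\rho\|_{\dot H^{1/2}}^2+M\|\rho\|_\infty^2\big).$$
Also $\|\rho^2\|_{L^1L^\infty}\le\eta^2$. Thus $\|V_j\|_{\mathcal V}=o(1)$, and
$$\|z_j-S\phi_j\|_Z=o(1),\qquad\|z_j\|_Z\lesssim n^{-1/2}. \tag{3.1}$$

If $j\ge l+3$, the support of $z_j(t)$ lies to the right of that of $z_l(t)$, at distance at least $M/(n\|\rho(t)\|_\infty)$. Suppose that $f,g\in Y\cap L^\infty L^1$ are supported, at each time, in the supports of $z_j$ and $z_l$ respectively. The kernel bound for $|D|m(D)$ then gives, for admissible $m$,
$$|\langle m(D)f,g\rangle_Y|\le C_n\eta^2\|f\|_{L^\infty L^1}\|g\|_{L^\infty L^1}\qquad\text{if }|j-l|\ge3. \tag{3.2}$$

**Step 2: block structure.** Define
$$\mathcal L_{jl}y=\bar z_j\mathcal D(z_l|D|y),\qquad\mathcal L'_{jl}y=\bar z_j\mathcal D'(z_l|D|y),\qquad A_jf=\bar z_jSf.$$
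By (3.1), $\|\mathcal L_{jl}\|\lesssim n^{-1}$ and $\|A_j\|_{L^2\to Y}\lesssim n^{-1/2}$. Directly from the definitions,
$$\mathcal L_{jl}^*=\mathcal L_{lj}',\qquad\mathcal L_{jl}-\mathcal L'_{jl}=-iA_jA_l^*.$$

By (3.2), $\mathcal L_{jl}^*\mathcal L_{j'l'}=o(1)$ if $|j-j'|\ge3$, and $\mathcal L_{jl}\mathcal L_{j'l'}^*=o(1)$ if $|l-l'|\ge3$. The Cotlar–Stein lemma therefore gives
$$\Big\|\sum_{|j-l|\le2}\mathcal L_{jl}\Big\|\lesssim n^{-1}.$$

Now let $\pm(j-l)\ge3$. By Proposition 2.3(b) and (3.1), the operators $\Pi_\mp\mathcal L_{jl}$, $\Pi_\pm\mathcal L'_{jl}$ and $\Pi_\mp\mathcal L'_{lj}=(\mathcal L_{jl}\Pi_\mp)^*$ are all $o(1)$. Hence
$$\mathcal L_{jl}=-i\,\Pi_\pm A_jA_l^*\Pi_\pm+o(1).$$

Define $A_\pm:(L^2)^{n+1}\to Y$ by $A_\pm(f_0,\dots,f_n)=\Pi_\pm\sum_jA_jf_j$. Let $T_\pm$ be the scalar matrix $(\mathbf 1_{\pm(j-l)\ge3})_{j,l}$, so that $\|T_\pm\|\le n$. We have shown that
$$\|\mathcal L-\mathcal L_0\|\lesssim n^{-1},\qquad\text{where }\ \mathcal L_0=-i\sum_\pm A_\pm T_\pm A_\pm^*. \tag{3.3}$$

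**Step 3: powers of $\mathcal L_0b$.** The operator matrices $A_\pm^*A_\pm$ and $A_\pm^*bA_\pm$ have entries of norm $O(1/n)$. By (3.2), their entries outside the band $|j-l|\le2$ are $o(1)$. In particular, $\|A_\pm\|^2\lesssim1/n$.

Let $G_\pm$ be the band part of $A_\pm^*bA_\pm$. Then $T_\pm G_\pm$ is strictly triangular, with entries of norm at most $C/n$. Schur's test gives
$$\|(T_\pm G_\pm)^{p-1}\|\le\Big(\frac Cn\Big)^{p-1}\binom n{p-1}\le\frac{C^{p-1}}{(p-1)!}.$$
Since $A_\pm^*bA_\mp=0$, we have
$$(\mathcal L_0b)^p=(-i)^p\sum_\pm A_\pm(T_\pm G_\pm)^{p-1}T_\pm A_\pm^*b+o(1).$$
Therefore
$$\|(\mathcal L_0b)^p\|\le\frac{C^p}{(p-1)!}+o(1). \tag{3.4}$$

**Step 4: terms containing a conjugation.** For signs $\epsilon,\epsilon'$, let $H=A_\epsilon^*\,b\,\mathcal CA_{\epsilon'}$. With the admissible multiplier $m(D)=\Pi_\epsilon b\Pi_{-\epsilon'}$, its entries satisfy
$$\langle H_{jl}g,f\rangle=\big\langle m(D)(z_l\overline{Sg}),\,\bar z_jSf\big\rangle_Y.$$
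By (3.2), each entry of $T_\epsilon HT_{\epsilon'}$ equals $\sum_{(j,l)\in\mathcal E}H_{jl}+o(1)$ for some subset $\mathcal E$ of the band. By (3.1), we may replace each $z_j$ by $S\phi_j$ at cost $o(1)$.

The functions $\phi_l\otimes\phi_j$ have boundedly overlapping supports, so
$$\Big\|\sum_{\mathcal E}\phi_l\otimes\phi_j\Big\|_2^2\lesssim n\cdot n^{-2}.$$
By Lemma 3.2, every entry of $T_\epsilon HT_{\epsilon'}$ has norm $O(n^{-1/2})$. The whole matrix thus has norm $O(n^{1/2})$. Since $\|A_\pm\|^2\lesssim1/n$,
$$\|\mathcal L_0\,b\,\mathcal C\mathcal L_0\|\lesssim n^{-1/2}. \tag{3.5}$$

**Conclusion.** Expand $((1+\mathcal C)\mathcal L_0b)^p$. Apart from $(1+\mathcal C)(\mathcal L_0b)^p$, every term contains the factor in (3.5). By (3.3)–(3.5),
$$\|K^p\|\le\frac{2C^p}{(p-1)!}+C_p\,n^{-1/2}+o(1).$$
Choose $p$ large, then $n$ large, and finally $\eta_0$ small. ∎

## 4. Local theory

Put $\|a\|_*=\sup_\xi|a(\xi)|/(1+|\xi|)$ and $\mathcal N_a(u,v,w)=\mathcal D(w\,a(D)(u\bar v))$. Place the frequencies $|\xi|>1$ of the potential in $Y'$ and the others in $L^1L^\infty$. For $|I|\le1$, Proposition 2.3(a) gives
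$$\|\mathcal N_a(u,v,w)\|_Z\lesssim\|a\|_*\|u\|_Z\|v\|_Z\|w\|_Z. \tag{4.1}$$
By §2, the solutions of (1.1) on $I$ are exactly the $u\in Z$ with $u=S\phi+\mathcal N_a(u,u,u)$.

**Proposition 4.1.** There are $r,\eta_1\in(0,1)$ and $C$, depending only on $M$ and $\Lambda$, such that the following holds. Let $|I|\le1$, and let $z$ be a free wave with $\|z(0)\|_2^2\le M$. Assume that $[z]_I$, $\|\phi-z(0)\|_2$ and $\|a_0\|_*$ are less than $\eta_1$.

Then (1.1) has exactly one solution with $\|u-z\|_Z\le r$. It is real-analytic in $\phi$. Two such solutions, with the same $z$ and $a_1$, satisfy
$$\|u-u'\|_Z\le C\big(\|\phi-\phi'\|_2+\|a_0-a_0'\|_*\big).$$

*Proof.* Take $\eta_1\le\eta_0$ and write $u=z+w$. The equation becomes
$$w=(1-\mathcal K_z)^{-1}\big[S(\phi-z(0))+\mathcal N_{a_1}(z,z,u)+\mathcal Q(w)+\mathcal N_{a_0}(u,u,u)\big],$$
where $\mathcal Q(w)$ collects the terms of $\mathcal N_{a_1}(u,u,u)$ that are quadratic or cubic in $w$.

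We have $\|\mathcal N_{a_1}(z,z,u)\|_Z\lesssim\Lambda[z]_I\|u\|_Z$. By (4.1) and Proposition 3.1, on the ball $\|w\|_Z\le r$ the right side has norm at most $C(\eta_1+r^2)$ and Lipschitz constant at most $C(\eta_1+r)$. Choose $r$ small, and then $\eta_1\ll r$.

The map is then a uniform contraction. It is polynomial in $(w,\phi,a_0)$, so the fixed point is Lipschitz in the parameters, and analytic by the implicit function theorem. ∎

**Proposition 4.2 (stability).** Given $M,\Lambda,E$, there are $\varepsilon>0$ and $C$ such that the following holds. Let $u$ solve (1.1) on $I$, where
$$|I|\le1,\qquad\|a_0\|_*<\eta_1/2,\qquad\sup_I\|u(t)\|_2^2\le M,\qquad\||u|^2\|_Y\le E.$$
Suppose that $d=\|\phi'-u(0)\|_2+\|a_0'-a_0\|_*<\varepsilon$. Then the equation with symbol $a_1+a_0'$ and datum $\phi'$ has a solution $u'$ on $I$. The pair $(u',|u'|^2)$ is real-analytic in $\phi'$, and
$$\|u'-u\|_{L^\infty L^2}+\||u'|^2-|u|^2\|_Y\le Cd.$$

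*Proof.* The potential $V=a(D)|u|^2$ satisfies $\|V\|_{\mathcal V}\le C(M,\Lambda,E)$. Given a small $\tau>0$, split $I$ into boundedly many intervals on which $\|V\|_{\mathcal V}\le\tau$. On each of them, (2.2) gives $\|u-z\|_Z\lesssim\tau\sqrt M$, where $z$ is the free wave that agrees with $u$ at the left endpoint.

Since $[z]_{\mathbb R}\lesssim M$, we can split further into boundedly many intervals $I_k=[t_k,t_{k+1}]$ with $[z]_{I_k}<\eta_1$. Fix $\tau=\tau(M,\Lambda)$ so small that $\|u-z\|_{Z(I_k)}<\min(r,\eta_1/2)$. On each $I_k$, $u$ is then the solution of Proposition 4.1.

Let $d_k=\|u'(t_k)-u(t_k)\|_2+\|a_0'-a_0\|_*$. If $d_k<\eta_1/2$, Proposition 4.1 constructs $u'$ on $I_k$, with $\|u'-u\|_{Z(I_k)}+d_{k+1}\le Cd_k$. The number of intervals depends only on $M,\Lambda,E$, so the induction closes for small $\varepsilon$. Proposition 2.3(a) controls the densities. ∎

**Scaling.** The function $\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$ has the same mass as $u$, and solves (1.1) with symbol $\lambda^{-1}a(\lambda\xi)$. This preserves $\Lambda$, while by (H)
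$$\|\lambda^{-1}a_0(\lambda\,\cdot)\|_*=\sup_\xi\frac{|a_0(\xi)|}{\lambda+|\xi|}\longrightarrow0\qquad(\lambda\to\infty). \tag{4.2}$$

*Proof of Theorem A.* Take $M>\|\phi\|_2^2$ and rescale so that $\|a_0\|_*<\eta_1$. Since $[S\phi]_{[0,T]}\to0$ as $T\to0$, Proposition 4.1 with $z=S\phi$ gives a local solution.

Every solution with datum $\phi$ satisfies
$$\|u-S\phi\|_{Z([0,T])}\le\|a(D)|u|^2\|_{\mathcal V([0,T])}\|u\|_X\to0\qquad(T\to0).$$
This gives local uniqueness, and hence uniqueness on any interval.

If $T^*<\infty$ and $|u|^2\in L^2([0,T^*);H^{1/2})$, then $V\in\mathcal V([0,T^*])$. So $u=S_V\phi$ extends to $T^*$, and then beyond it. This contradicts maximality.

Finally, let $T<T^*$ and take $M>\sup_{[0,T]}\|u\|_2^2$. Rescale by (4.2), and apply Proposition 4.2 on consecutive intervals of length at most one. ∎

**Lemma 4.3.** If $\phi$ is Schwartz, then $u\in C^1(I;\mathcal S)$ on every compact interval $I$ of existence.

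*Proof.* Let $G_{k,y}\phi=e^{ikx}\phi(x-y)$. By Galilean invariance, the solution with datum $G_{k,y}\phi$ is $S(t)G_{k,y}S(-t)u(t)$. The map $(k,y)\mapsto G_{k,y}\phi\in L^2$ is smooth. By Theorem A, so is $(k,y)\mapsto G_{k,y}S(-t)u(t)\in C(I;L^2)$ near the origin.

Differentiating there gives $x^\alpha\partial_x^\beta S(-t)u\in C(I;L^2)$ for all $\alpha,\beta$. So $u\in C(I;\mathcal S)$, and the equation gives the time derivative. ∎

## 5. The Calogero–Moser equation

Let $a(D)=2\sigma D\Pi$, where $\Pi=\Pi_+$. Until §5.4, $\phi\in\mathcal B_M$ is Schwartz. Let $u$ be its solution on the maximal two-sided interval $I_{\max}$, and put
$$\rho=|u|^2,\qquad J(t)=\|\rho(t)\|^2_{\dot H^{1/2}}+\frac\sigma3\int\rho(t)^3dx,\qquad c=\min\Big(1,1+\frac{\sigma M}{2\pi}\Big)>0.$$

### 5.1. The Lax pair

Define symmetric operators on $\mathcal S(\mathbb R)$, with functions acting by multiplication:
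$$L(t)=D+\sigma u\Pi\bar u,\qquad B(t)=D^2+2\sigma uD\Pi\bar u.$$
Then $iu_t=Bu$ and $i\dot L=[B,L]$. The second relation follows from the first and from the identities
$$[D^2,u\Pi\bar u]+2[uD\Pi\bar u,D]=(D^2u)\Pi\bar u-u\Pi(D^2\bar u),$$
$$[uD\Pi\bar u,u\Pi\bar u]=u\Pi(D\rho)\Pi\bar u=u\big\{(D\Pi_+\rho)\Pi+\Pi(D\Pi_-\rho)\big\}\bar u.$$
Since $i[\Pi,x]f=\frac1{2\pi}\int f$, we also have
$$i[B,x]=2L,\qquad\Omega(t):=i[L(t),x]=1+\frac\sigma{2\pi}\langle\,\cdot\,,u(t)\rangle u(t)\ge c.$$

The equation $if_t=Bf$ has a unitary propagator $U(t)$ with $U(0)=1$. Both $U(t)$ and $U(t)^*$ act continuously on $\mathcal S$, locally uniformly and strongly continuously in $t$.

To see this, replace $D\Pi$ by the bounded multiplier $\min(\xi_+,N)$. The resulting operator is symmetric, and its commutator with $\partial_x^k$ maps $H^k$ to $L^2$ uniformly in $N$. Energy estimates then give, as $N\to\infty$, solutions in every $H^k$ from any initial time. They conserve the $L^2$ norm and so are unique. Since $uD\Pi\bar u$ maps $H^\infty$ to $\mathcal S$, Duhamel's formula gives the Schwartz bounds.

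Write $L_0=L(0)$. Differentiating in $t$ shows that
$$u(t)=U(t)\phi,\qquad U(t)^*L(t)U(t)=L_0,\qquad U(t)^*xU(t)=x+2tL_0. \tag{5.1}$$

### 5.2. The identity

**Lemma 5.1.** The function $J$ is bounded on $I_{\max}$. If $I_{\max}=\mathbb R$, then $J\in L^1(\mathbb R)$ and $\int J\,dt=\frac12\|\phi\|_2^4$.

*Proof.* **A two-particle formula for $J$.** On $\mathcal S(\mathbb R^2)$, set
$$\mathbf X=x_1-x_2,\qquad\mathbf L=L_0\otimes1-1\otimes L_0,\qquad\mathbf X_t=\mathbf X+2t\mathbf L,\qquad\Psi=\phi\otimes\phi.$$
Then
$$\boldsymbol\Omega:=i[\mathbf L,\mathbf X]=\Omega(0)\otimes1+1\otimes\Omega(0)\ge2c.$$
Both $\boldsymbol\Omega$ and $[\mathbf X,\boldsymbol\Omega]$ are bounded on $L^2$.

The function $W(t)=(Lu\otimes u-u\otimes Lu)/(x_1-x_2)$ is Schwartz, because its numerator is Schwartz and vanishes on the diagonal. Put $\Phi(t)=(U(t)\otimes U(t))^*W(t)$. By (5.1),
$$\mathbf X_t\Phi(t)=\mathbf L\Psi. \tag{5.2}$$

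Let $\mathcal H$ be the Hilbert transform, so that $\Pi=\frac12(1+i\mathcal H)$ and $\partial_x\mathcal H=|D|$. Then
$$\langle\Phi,\Psi\rangle=\langle W,u\otimes u\rangle=2\pi\int\bar u\,(Lu)\,\mathcal H\rho\,dx,\qquad\operatorname{Im}(\bar uLu)=-\tfrac12\rho_x+\tfrac\sigma2\rho\,\mathcal H\rho.$$
Taking the real part of $\int(\rho+i\mathcal H\rho)^3=0$ gives $\int\rho(\mathcal H\rho)^2=\frac13\int\rho^3$. Hence
$$\operatorname{Im}\langle\Phi(t),\Psi\rangle=\pi J(t). \tag{5.3}$$

**Commutator estimates.** Let $\mathbf P$ be either $\mathbf L$ or $-\mathbf X/(2t)$. In both cases $i[\mathbf P,\mathbf X_t]=\boldsymbol\Omega$. So for $f\in\mathcal S(\mathbb R^2)$,
$$\langle\boldsymbol\Omega f,f\rangle=-2\operatorname{Im}\langle\mathbf P\mathbf X_tf,f\rangle.$$
Apply this also to $\mathbf Pf$, using $\mathbf X_t\mathbf P=\mathbf P\mathbf X_t+i\boldsymbol\Omega$:
$$3\langle\boldsymbol\Omega\mathbf Pf,\mathbf Pf\rangle=-2\operatorname{Im}\langle\mathbf P^2\mathbf X_tf,\mathbf Pf\rangle-2\operatorname{Re}\langle[\mathbf P,\boldsymbol\Omega]f,\mathbf Pf\rangle.$$
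Consequently,
$$c\|f\|_2\le\|\mathbf P\mathbf X_tf\|_2,\qquad3c\|\mathbf Pf\|_2\le\|\mathbf P^2\mathbf X_tf\|_2+\|[\mathbf P,\boldsymbol\Omega]f\|_2. \tag{5.4}$$
With $\mathbf P=\mathbf L$, (5.2) gives $c\|\Phi(t)\|_2\le\|\mathbf L^2\Psi\|_2$. So $J$ is bounded.

**The time integral.** Assume that $I_{\max}=\mathbb R$, and put $R(t)=\Phi(t)-\Psi/(2t-i)$. Then
$$(\mathbf X+2t\mathbf L)R(t)=-\frac{(\mathbf X+i\mathbf L)\Psi}{2t-i}. \tag{5.5}$$
For $|t|\ge1$, (5.4) with $\mathbf P=-\mathbf X/(2t)$ gives $\|R\|_2=O(t^{-2})$, and then $\|\mathbf XR\|_2=O(t^{-2})$. By (5.5), also $\|\mathbf LR\|_2=O(t^{-2})$.

Let $F_0,F_1,F_2$ be the transforms $\int e^{-i\omega t}(\cdot)\,dt$ of $R$, $\mathbf XR$ and $\mathbf LR$. They are continuous $L^2$-valued functions of $\omega$ that vanish at infinity. The transform of $(2t-i)^{-1}$ vanishes for $\omega>0$. So (5.5) gives $F_2'=\frac i2F_1$ on $(0,\infty)$, first in distributions and then classically.

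Next, take $f=R(t)$ and $g=R(s)$ in
$$\langle\boldsymbol\Omega f,g\rangle=i\langle\mathbf Xf,\mathbf Lg\rangle-i\langle\mathbf Lf,\mathbf Xg\rangle,$$
and integrate against $e^{-i\omega(t-s)}dt\,ds$. For $\omega>0$ this yields
$$\frac d{d\omega}\|F_2\|_2^2=-\operatorname{Im}\langle F_1,F_2\rangle=\tfrac12\langle\boldsymbol\Omega F_0,F_0\rangle\ge c\|F_0\|_2^2.$$
Thus $\|F_2\|_2^2$ is nonnegative and nondecreasing on $(0,\infty)$, and it tends to zero at $+\infty$. It must vanish there, and hence so does $F_0$.

By continuity, $\int R\,dt=F_0(0)=0$. Now (5.3) shows that $J\in L^1$ and
$$\pi\int J\,dt=\|\Psi\|_2^2\int\frac{dt}{4t^2+1}=\frac\pi2\|\phi\|_2^4.\qquad∎$$

### 5.3. Coercivity

For $\sigma<0$, the two terms of $J$ have opposite signs. The next lemma handles this up to the threshold.

**Lemma 5.2.** There is a function $e\ge0$ with $\int_{I_{\max}}e\,dt\le C(\sigma,M)$ such that
$$\|\rho(t)\|^2_{\dot H^{1/2}}\le2J(t)+e(t).$$

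*Proof.* For $\sigma\ge0$, take $e=0$. Assume $\sigma<0$, so that $c<1$ and $c\le\Omega(t)\le1$.

**Step 1: an uncertainty principle.** Let $\theta=(1-c)/(1+c)\in(0,1)$. Let $P=L(t)+\alpha x+\beta$ with $\alpha,\beta\in\mathbb R$. We claim that, for $g\in\mathcal S$, $x_0\in\mathbb R$ and $0<r\le r'$,
$$\int_{|x-x_0|\le r}|g|^2\lesssim_c\Big(\frac r{r'}\Big)^{1-\theta}\big(\|g\|_2^2+r'\|g\|_2\|Pg\|_2\big). \tag{5.6}$$

For $s>0$, write $(x-x_0-is)^{-1}=q_s+ip_s$ with $q_s,p_s$ real. Then
$$\partial_sp_s=q_s^2-p_s^2,\qquad p_s/s=q_s^2+p_s^2,\qquad|q_s|\le\frac1{2s}.$$
Since $i[P,x]=\Omega$, we have $i[P,q_s\pm ip_s]=-(q_s\pm ip_s)\Omega(q_s\pm ip_s)$. Averaging over the two signs gives
$$i[P,q_s]=p_s\Omega p_s-q_s\Omega q_s\ge cp_s^2-q_s^2=-\tfrac{1+c}2\,s^{-\theta}\partial_s(s^\theta p_s).$$
So $h(s)=\int p_s|g|^2$ satisfies $-(s^\theta h)'\le2s^{\theta-1}\|g\|_2\|Pg\|_2$. Integrate from $r$ to $r'$. The claim follows because $h(r')\le\|g\|_2^2/r'$ and $\int_{|x-x_0|\le r}|g|^2\le2rh(r)$.

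**Step 2: the concentration scale.** We use the Gagliardo–Nirenberg inequality
$$\|f\|_3^3\lesssim\|f\|_1\|f\|^2_{\dot H^{1/2}}. \tag{5.7}$$
Its local form on an interval $Q$ follows by extension, Poincaré's inequality and scaling:
$$\int_Q\rho^3\lesssim\Big(\int_Q\rho\Big)\iint_{Q\times Q}\frac{|\rho(x)-\rho(y)|^2}{|x-y|^2}\,dx\,dy+|Q|^{-2}\Big(\int_Q\rho\Big)^3.$$

Fix a small $\varepsilon=\varepsilon(\sigma)>0$. If $\|\phi\|_2^2\le\varepsilon$, then (5.7) proves the lemma with $e=0$.

Otherwise, let $r(t)$ be the least length of an interval on which $\rho(t)$ has mass $\varepsilon$. The function $r$ is lower semicontinuous and satisfies $r(t)\ge\varepsilon/\|\rho(t)\|_\infty$. Every interval of length $r(t)$ carries mass at most $\varepsilon$. Summing the local inequality over a partition into such intervals gives
$$\int\rho^3\le C\varepsilon\|\rho\|^2_{\dot H^{1/2}}+C\varepsilon^2M\,r(t)^{-2}.$$
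For small $\varepsilon$, this is the required inequality with $e=C(\sigma,M)\,r^{-2}$. It remains to bound $\int r^{-2}dt$.

**Step 3: almost orthogonality in time.** Fix $\zeta\in C_c^\infty((-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac23,\frac23]$. Choose $x_t$ so that $\zeta_t(x)=\zeta((x-x_t)/r(t))$ satisfies $\int\zeta_t\rho(t)\ge\varepsilon$. Taking the first suitable rational in a fixed enumeration makes $x_t$ measurable in $t$.

Put $\Theta_t=U(t)^*\zeta_tU(t)$. Then $0\le\Theta_t\le1$ and $\langle\Theta_t\phi,\phi\rangle\ge\varepsilon$.

For $s\ne t$ and $f\in\mathcal S$, let $g=U(t)U(s)^*\zeta_sf$. By (5.1),
$$\big(x-x_s+2(s-t)L(t)\big)g=U(t)U(s)^*(x-x_s)\zeta_sf.$$
So $P=L(t)+\frac{x-x_s}{2(s-t)}$ satisfies $\|Pg\|_2\le r(s)\|f\|_2/|t-s|$. Apply (5.6) with $x_0=x_t$, $r=r(t)$ and $r'=|t-s|/r(s)$. For any $A\ge1$, we obtain
$$\|\Theta_t\Theta_s\|\lesssim_cA^{-(1-\theta)/2}\qquad\text{if }|t-s|\ge A\,r(t)r(s).$$

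On a compact interval $I\subset I_{\max}$, let $d\nu=r^{-2}dt$ and $N=\nu(I)<\infty$. If $|t-s|<A\,r(t)r(s)$ and $r(s)\ge r(t)$, then
$$r(s)^{-2}\le\min\big(r(t)^{-2},\,A^2r(t)^2|t-s|^{-2}\big).$$
The right side has integral $4A$ in $s$. By symmetry, the pairs with $|t-s|<A\,r(t)r(s)$ have $\nu\otimes\nu$-measure at most $8AN$. Therefore
$$\varepsilon^2N^2\le M\Big\|\int_I\Theta_t\phi\,d\nu\Big\|_2^2\le M^2\big(8AN+C_cA^{-(1-\theta)/2}N^2\big).$$
Choose $A$ large enough to absorb the last term. This gives $N\le C(\sigma,M)$, uniformly in $I$. ∎

### 5.4. Proof of Theorem B

Let $\phi\in\mathcal B_M$ be Schwartz. By Lemmas 5.1 and 5.2, $\int\|\rho\|^2_{\dot H^{1/2}}dt$ is finite over every bounded subinterval of $I_{\max}$. Mass conservation controls the low frequencies of $\rho$. So the blow-up criterion of Theorem A gives $I_{\max}=\mathbb R$. The two lemmas now give (1.2) and
$$\|\rho\|^2_{L^2(\mathbb R;\dot H^{1/2})}\le M^2+C(\sigma,M)=:E^2. \tag{5.8}$$

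Since CM is scale invariant, Proposition 4.2 with $a_0=a_0'=0$ holds on intervals of any length, with the same constants.

Given any $\phi\in\mathcal B_M$, choose Schwartz $\phi_n\in\mathcal B_M$ converging to $\phi$. By (5.8) and Proposition 4.2, the solution $u$ with datum $\phi$ is global. Moreover, $u_n\to u$ in $L^\infty(\mathbb R;L^2)$ and $|u_n|^2\to|u|^2$ in $L^2(\mathbb R;\dot H^{1/2})$. By (5.7), also $|u_n|^2\to|u|^2$ in $L^3(\mathbb R^2)$. Thus (1.2) and (5.8) hold for $u$.

Proposition 4.2 now applies at every point of the convex set $\mathcal B_M$, with uniform constants. This gives the Lipschitz bound.

Finally, $V=a(D)|u|^2\in L^2(\mathbb R;\dot H^{-1/2})$. For large $t<t'$, (2.2) gives $\|u\|_{X([t,t'])}\lesssim\sqrt M$, and hence
$$\|S(-t')u(t')-S(-t)u(t)\|_2\lesssim\sqrt M\,\|V\|_{Y'([t,t'])}\to0\qquad(t\to\infty).$$
Negative times are symmetric. ∎

## 6. Proofs of Theorem C and Corollary D

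*Proof of Theorem C.* The symbol $a_1=\sigma(\xi+|\xi|)$ is invariant under scaling. By (4.2), we may therefore assume that $\|a_0\|_*$ is as small as we wish in terms of $\sigma$ and $M$.

For $\phi\in\mathcal B_M$, apply Proposition 4.2 to the CM solution with datum $\phi$, which obeys (5.8). It follows that the solution of the perturbed equation exists on $[0,1]$, with
$$\sup_{[0,1]}\|u\|_2^2\le M+1,\qquad\||u|^2\|_{Y([0,1])}\le E+1.$$
Apply Proposition 4.2 again, now to these solutions and with parameters $M+1$ and $E+1$. This shows that the solution map on $[0,1]$ is Lipschitz on $\mathcal B_M$.

If $\operatorname{Im}a_0\le0$, then $u(1)\in\mathcal B_M$. Iterating and undoing the scaling gives global forward existence and (1.3). If $a_0$ is real, mass is conserved and the equation is reversible. ∎

*Proof of Corollary D.* For INLS, $a_0=\sigma(\xi\coth h\xi-|\xi|)+\gamma$ is real and bounded, so Theorem C applies. Taking $\phi'=\phi(\cdot+y)$ in (1.3) gives
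$$\|u(t,\cdot+y)-u(t)\|_2\le Ce^{C|t|}\|\phi(\cdot+y)-\phi\|_2\qquad\text{for all }\phi\in\mathcal B_M.$$
The same bound holds for CM. Equicontinuity is therefore preserved on bounded time intervals.

Hence $M^*=\infty$ for $\sigma=1$ and $M^*\ge2\pi$ for $\sigma=-1$. For CM, the reverse inequality $M^*\le2\pi$ is recorded in [CFL2, §1]. ∎
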